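# The Curie–Weiss law and logarithmic corrections for long-range Ising models at the upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetization of the critical Curie–Weiss model has a quartic limit law and super-Gaussian tails. Lattice Ising models are predicted to share this behavior down to the upper critical dimension, where logarithms appear. We prove the marginal case for the interaction $|x|^{-3d/2}$ in dimensions $d=1,2,3$. (1) On a torus with $N$ sites, the magnetization has the quartic law on the scale $N^{-1/4}(\log N)^{1/4}$, throughout a window of width $N^{-1/2}(\log N)^{-1/6}$ around $\beta_c$. (2) In infinite volume, the susceptibility and the critical isotherm carry logarithmic corrections with exponent $1/3$. (3) The critical magnetization satisfies a quartic concentration inequality on every torus. No small parameter is assumed.

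## 1. Introduction

In 1972, Fisher, Ma and Nickel [9] predicted the critical behavior of ferromagnets with interaction $|x|^{-d-\alpha}$, $\alpha<2$. For $\alpha<d/2$ they should imitate the Curie–Weiss model. The case $\alpha=d/2$ is the counterpart of dimension four for the nearest-neighbor model, and there the power laws should acquire fractional powers of a logarithm. Brézin and Zinn-Justin [5] later argued that on a torus, at and above the upper critical dimension, the whole law of the magnetization is that of the Curie–Weiss model. The rigorous renormalization group has confirmed such predictions for weakly coupled or hierarchical models. In this paper, we prove them at $\alpha=d/2$ for Ising spins on the Euclidean lattice.

Section 2 contains the results, two examples and an outline of the method. Section 3 contains the proofs.

## 2. Results and examples

Our starting point is the following inequality of Chatterjee and Dey.

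**Proposition 1** ([8], Proposition 4). *The average spin $m$ of the critical Curie–Weiss model on $N$ sites satisfies $\mathbb P(N^{1/4}|m|\ge x)\le 2e^{-cx^4}$ for all $x\ge0$, where $c>0$ is an absolute constant.*

Fix $d\in\{1,2,3\}$ and $\gamma\ge0$, and put $\alpha=d/2$. Define $J(0)=0$ and
$$J(x)=|x|^{-3d/2}+\gamma\,\mathbf 1\{|x|=1\},\qquad x\in\mathbb Z^d\setminus\{0\},$$
where $|\cdot|$ is the Euclidean norm. The Ising model gives $\sigma\in\{-1,1\}^{\mathbb Z^d}$ the formal weight
$$\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\sigma_x\sigma_y+h\sum_x\sigma_x\Big).$$
Let $M(\beta,h)=\langle\sigma_0\rangle$ for $h>0$. Let $\chi(\beta)=\sum_x\langle\sigma_0\sigma_x\rangle$ in the free state at $h=0$. The critical point $\beta_c\in(0,\infty)$ is where $\chi$ becomes infinite.

On the torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ we use the periodized interaction $\sum_zJ(x+nz)$. We write $N=n^d$ and $m=N^{-1}\sum_x\sigma_x$. Finally, let
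$$a=\int_{\mathbb R^d}\frac{1-\cos x_1}{|x|^{3d/2}}\,dx,\qquad b=\frac{3|S^{d-1}|}{2(2\pi)^da^2},\qquad |S^0|=2 .$$

**Theorem 2.** *There is a constant $A=A(d,\gamma)\in(0,\infty)$ with the following property. Fix $s\in\mathbb R$ and consider $\mathbb T_n$ at zero field and*
$$\beta=\beta_c\big(1+sA^{-1}N^{-1/2}(b\log n)^{-1/6}\big).$$
*Then*
$$X_n=\sqrt{\beta_c}\,\Big(\frac N{b\log n}\Big)^{1/4}m$$
*converges, in law and with its moment generating function, to the distribution with density proportional to $\exp(sx^2/2-x^4/24)$.*

**Theorem 3.** *With the same constant $A$, as $\beta\uparrow\beta_c$ and $h\downarrow0$,*
$$\chi(\beta)\sim\frac1{A(\beta_c-\beta)}\Big(\frac{2b}d\log\frac1{\beta_c-\beta}\Big)^{1/3},\qquad M(\beta_c,h)\sim\Big(\frac{8b}{d\beta_c^2}\,h\log\frac1h\Big)^{1/3}.$$

**Proposition 4.** *There is $c=c(d,\gamma)>0$ such that at $\beta=\beta_c$ and $h=0$, for all $n\ge2$ and $x\ge0$,*
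$$\mathbb P\big((N/\log N)^{1/4}|m|\ge x\big)\le2e^{-cx^4}.$$

For these models, the bubble-diagram method of Aizenman and Fernández [3] gives the mean-field exponents up to logarithms, with upper and lower bounds that do not match. Panis [19] proved that the infinite-volume scaling limits are Gaussian, building on Aizenman and Duminil-Copin [2]. The finite-size predictions were tested numerically by Luijten and Blöte [16].

Exact logarithmic corrections are known for weakly coupled $\varphi^4$ models in dimension four [12, 4]. Quartic laws are known for weakly coupled models on hierarchical [17] and Euclidean [20] tori, and for the Ising model on random regular graphs [22]. The hierarchical Ising model in dimension four was treated with computer assistance in [11].

The nearest-neighbor analogue of Theorem 2 is conjectured in [15]. Our method uses the long edges and does not settle that conjecture. We also do not treat the spontaneous magnetization.

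### 2.1. Example: The chain and the plane

For Dyson's chain with interaction $|x|^{-3/2}$, we have $a=2\sqrt{2\pi}$ and $b=3/(16\pi^2)$. For the planar ferromagnet with interaction $|x|^{-3}$, we have $a=2\pi$ and $b=3/(16\pi^3)$. In the latter case,
$$\beta_c^2\,M(\beta_c,h)^3\sim\frac3{4\pi^3}\,h\log\frac1h .$$
The right side does not depend on $\gamma$, although for large $\gamma$ the nearest-neighbor interaction dominates at short distances. In every case, the critical ratio $\mathbb Em^4/(\mathbb Em^2)^2$ tends to the Curie–Weiss value $\Gamma(1/4)^4/(8\pi^2)$.

### 2.2. The flow of the Ursell functions

We switch on the edges in order of length and follow the cumulants. This idea comes from Hutchcroft's work on long-range percolation [13], which gives logarithmic corrections for that model. For spins, the resulting equations are a form of Polchinski's equation [21]. The point here is that all their terms have known signs, and these signs allow the hierarchy to be truncated without a small coupling.

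Put $\varphi_x=\sqrt\beta\,\sigma_x$. A *coupling* is an even, nonnegative, summable function $K$ on $\mathbb Z^d$ or on a torus. It defines the weight $\exp(\frac12\sum K(x-y)\varphi_x\varphi_y)$, with free boundary conditions on $\mathbb Z^d$. Let $u_{2k}$ be the joint cumulants (Ursell functions) of $\varphi$, and let $G(x)=u_2(0,x)$. Define
$$U_{2k}=\sum_{x_2,\dots,x_{2k}}|u_{2k}(0,x_2,\dots,x_{2k})|,\qquad U=U_2,$$
$$\lambda=\frac{U_4}{U^4},\qquad V=\frac{U_6}{\lambda^2U^7},\qquad W=\frac{U_8}{\lambda^3U^{10}}.$$

Besides the Griffiths, GHS and FKG inequalities, and uniqueness of the Gibbs state for $h>0$, we use the following known facts.

**(A)** [23, 7] At any points, distinct or not, $(-1)^{k-1}u_{2k}$ is nonnegative and nondecreasing in $\beta$ and $K$.

**(B)** (Lee–Yang; see [18].) If $\Sigma$ is the sum of $\varphi_x$ over a finite set, then $\log\mathbb Ee^{h\Sigma}=\sum_i\log(1+h^2/\theta_i^2)$ with real $\theta_i$. Hence this function is concave in $h^2$. For $h\ge0$, it and its derivative lie between their successive Taylor polynomials. The cumulants of $\Sigma$ satisfy $\kappa_6\le C|\kappa_4|^{3/2}$, and $\mathbb E\Sigma^{2k}\le C_k\kappa_2^k$.

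**(C)** [1] $|u_4(x_1,\dots,x_4)|\le2\beta^{-2}\sum_y\prod_iG(x_i-y)$.

**(D)** [14, 24] At points of diameter $R$, we have $|u_{2k}|\le C_k\sup_{|z|\ge R/2k}G(z)$. If $K$ has finite range and $U<\infty$, then $G$ decays exponentially, uniformly for nearby parameters and on large tori. The $U_{2k}$ are then smooth in the parameters, and are the limits of their torus versions.

**(E)** [10, 3] The interaction $J$ is reflection positive, so $\hat G(k)\le C|k|^{-d/2}$ for $\beta<\beta_c$. By the Riemann–Lebesgue lemma, $g_c(x):=\langle\sigma_0\sigma_x\rangle_{\beta_c}$ tends to $0$ at infinity.

Let $K$ vary with derivative $\dot K\ge0$, and put $j=\sum_x\dot K(x)$. Differentiating a cumulant gives
$$\dot u(X)=\frac12\sum_{v,w}\dot K(v-w)\Big\{\sum_{Y\subset X}u(Y,v)\,u(X\setminus Y,w)+u(X,v,w)\Big\}.\tag1$$
By (A), the products have the sign of $u(X)$, while the last term, the *loop*, has the opposite sign. Summing over positions,
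$$\begin{aligned}\dot U&=jU^2-L_2,&\dot U_6&=j(6UU_6+10U_4^2)-L_6,\\ \dot U_4&=4jUU_4-L_4,\qquad&\dot U_8&=j(8UU_8+56U_4U_6)-L_8,\end{aligned}\tag2$$
where $0\le L_{2k}\le\frac12\|\dot K\|_\infty U_{2k+2}$.

Put $\eta=L_2/(jU^2)$ and $\varrho=\|\dot K\|_\infty U^2/j$, and write $f'=\dot f/(jU)$. Then (2) gives
$$\frac d{dt}\frac1U=-j(1-\eta),\qquad0\le\eta\le\tfrac12\varrho\lambda,\qquad4\eta-\tfrac12\varrho\lambda V\le(\log\lambda)'\le4\eta,\tag3$$
$$V'\le10-V+\varrho\lambda V^2,\qquad W'\le56V-2W+\tfrac32\varrho\lambda VW.\tag4$$
We record one consequence.

**(P)** While $\varrho\lambda\le1/100$, any bound $V\le V_0$ with $V_0\in[20,30]$ persists, and under it $|(\log\lambda)'|\le15\varrho\lambda$.

Now fix a smooth nonincreasing function $\phi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $t\ge0$, put $r=e^t$ and
$$J_t(x)=J(x)\phi(|x|/r),\qquad\mu_t=\sum_x(J-J_t)(x).$$
For $t\ge1$ we have $\dot J_t(x)=r^{-d-\alpha}\psi(x/r)$, where $\psi\ge0$ is smooth and supported in $\{1/2\le|x|\le1\}$. Hence, for large $t$,
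$$j\asymp\mu\asymp r^{-\alpha},\qquad jU\asymp\mu U,\qquad\varrho\le C(\mu U)^2.\tag5$$
The last bound is where $\alpha=d/2$ enters.

Unless stated otherwise, all quantities refer to $J_t$ on $\mathbb Z^d$. Let $\partial=\beta\,\partial/\partial\beta$ and $Z=-\partial(1/U)$. The first lemma brings the flow into the region where (P) applies.

**Lemma 5.** *At $\beta_c$, we have $U<\infty$ for all $t$, and $\mu U\to1$ as $t\to\infty$. Moreover, $\lambda\to0$ as $t\to\infty$ and $\beta\to\beta_c$ with $\beta\le\beta_c$.*

The next result solves the flow. Define
$$\mathcal R=\{t\ge t_0,\ -\delta\le\beta-\beta_c\le\delta e^{-\alpha t}\},\qquad\mathcal R_0=\{t\ge t_0,\ |\beta-\beta_c|\le\delta e^{-\alpha t}\}.$$

**Proposition 6.** *There are $t_0,\delta,A>0$ such that the following hold.*

(i) *In $\mathcal R$, we have $\mu U\le2$, $V\le25$, $Z\le C$ and*
$$\Big|\frac d{dt}\log\lambda\Big|+\Big|\frac d{dt}\log Z\Big|\le C(\mu U)^3\lambda.$$

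(ii) *In $\mathcal R_0$, we have $\mu U\ge1/2$, and $G(x)\le Cr^{-\alpha}e^{-c|x|/r}$ for $|x|\ge r$. Uniformly there, as $t\to\infty$,*
$$\lambda\sim(bt)^{-1},\qquad Z\sim A(bt)^{-1/3}.$$

(iii) *At $\beta_c$, we have $1/U=\mu(1+O(1/t))$.*

The last lemma transfers this information to the torus. Related covering inequalities appear in [15] for the two-point function and in [25] for the magnetization.

**Lemma 7.** (i) *For all $\beta,h>0$, the mean magnetization on $\mathbb T_n$ is at most $M(\beta,h)$.*

(ii) *For $(\beta,t)\in\mathcal R_0$, $n\ge2r$ and $k\le3$, the periodization of $J_t$ satisfies*
$$|U_{2k}^{\mathbb T_n}-U_{2k}|\le Ce^{-cn/r}U^{3k-2}.$$

To prove Theorem 2, we run the flow until only a constant coupling is missing. That coupling is a Curie–Weiss interaction. We treat it by a Gaussian transform and (B), much as in [6].

## 3. Proofs

We first deduce the main results from Proposition 6 and Lemma 7. The constants $c,C$ may depend on $d,\gamma,\phi$.

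### 3.1. Proof of Theorem 2

Put $\ell=\log n$ and $w=(Nb\ell)^{-1/2}$. Choose $t$ so that $r=n\ell^{-1/20}$. Then $(\beta,t)\in\mathcal R_0$ for large $n$. By Proposition 6(iii), and by integrating $Z$ from $\beta_c$ to $\beta$,
$$1/U-\mu_t=-sw+o(w),\qquad\lambda\sim(b\ell)^{-1}.$$
By Lemma 7(ii), the same relations hold on $\mathbb T_n$, and $V\le30$ there.

The periodization of $J-J_t$ lies between $cn^{-d-\alpha}$ and $Cr^{-d-\alpha}$. Write it as
$$\tilde J+\mu_*/N,\qquad\tilde J\ge0,\quad\mu_*=cn^{-\alpha}.$$
On the torus, add $v\tilde J$ to $J_t$, with $v$ running from $0$ to $1$. Here $j=\mu_t-\mu_*\asymp r^{-\alpha}$. Define
$$D=1/U-\mu_*-(1-v)j,$$
so that $dD/dv=j\eta$ by (3).

As long as $U\le2/\mu_*$ and $\lambda\le2/(b\ell)$, we have $\varrho\le C\ell^{3/20}$ and $jU\le C\ell^{3/40}$. By (3) and (P), the bound $V\le30$ persists, $\log\lambda$ changes by $O(\ell^{-3/4})$, and $D$ changes by $O(n^{-\alpha}\ell^{-3/4})=o(w)$. The two assumed bounds therefore hold up to $v=1$. At that point,
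$$1/U-\mu_*=-sw+o(w),\qquad\lambda\sim(b\ell)^{-1},\qquad V\le30.\tag6$$

Let $\Sigma=\sum_x\varphi_x$, and let $F(h)=\log\mathbb Ee^{h\Sigma}$ in the model with $v=1$. The full model is this one tilted by $\exp(\mu_*\Sigma^2/2N)$. In the full model, put $Y=\Sigma/N+(N\mu_*)^{-1/2}\xi$, where $\xi$ is an independent standard Gaussian. Then $Y$ has density proportional to $\exp(F(\mu_*y)-N\mu_*y^2/2)$. By (B), the exponent equals
$$N\Big\{\tfrac12\mu_*(\mu_*U-1)y^2-\tfrac1{24}\lambda(\mu_*U)^4y^4+O(\lambda^2Uy^6)\Big\}.$$

Substitute $y=(b\ell/N)^{1/4}x$. By (6), the exponent converges locally uniformly to $sx^2/2-x^4/24$. It is concave in $x^2$. So for each $\Lambda$ it is at most $C_\Lambda-\Lambda x^2$ when $n$ is large. Thus the moment generating function of $(N/b\ell)^{1/4}Y$ converges. The rescaled Gaussian summand has variance $O(\ell^{-1/2})$, and the theorem follows. ∎

### 3.2. Proof of Theorem 3

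*Susceptibility.* Let $\varepsilon=\beta_c-\beta$, and define $T$ by $\varepsilon=\delta e^{-\alpha T}$. Put $T_1=T+\log T$. For every $\tilde\beta\in[\beta,\beta_c]$, we have $(\tilde\beta,T)\in\mathcal R_0$. By Proposition 6(i), $\lambda$ and $Z$ change by a factor $1+o(1)$ on $[T,T_1]$.

Integrating $Z$ in $\tilde\beta$ gives $1/U(\beta,T_1)\ge c\varepsilon T^{-1/3}$. On the other hand, $\mu_{T_1}\le C\varepsilon T^{-1/2}$. By (3), it follows that $1/U(\beta,t)\ge\mu_{T_1}$ for all $t\ge T_1$. Hence $\int_{T_1}^\infty(\mu U)^3dt\le C$, and Proposition 6(i) yields
$$Z(\beta,t)\sim A(bT)^{-1/3}\qquad\text{uniformly in }t\ge T_1.$$
Now $T\sim(2/d)\log(1/\varepsilon)$, $Z\le C$, and
$$\frac1{\beta\chi(\beta)}=\lim_{t\to\infty}\int_\beta^{\beta_c}Z(\tilde\beta,t)\,\frac{d\tilde\beta}{\tilde\beta}.$$
This proves the first formula.

*Isotherm.* Work at $\beta_c$. Let $\mathcal M(h)$ be the mean of $\varphi_0$ in the field $h\sum\varphi_x$, and let $\mathcal M_t(h)$ be the same quantity for $J_t$. Undoing the scaling shows that it suffices to prove
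$$\mathcal M(h)\sim m_h:=\Big(\frac{8b}d\,h\log\frac1h\Big)^{1/3}.$$

For the lower bound, take $h=\Lambda N^{-3/4}(b\ell)^{-1/4}$ with $\Lambda$ fixed. The density proportional to $e^{\Lambda x-x^4/24}$ has mean $(1+o(1))(6\Lambda)^{1/3}$ as $\Lambda\to\infty$. Also, $\ell\sim\frac4{3d}\log\frac1h$. So Theorem 2 and Lemma 7(i) give $\liminf\mathcal M(h)/m_h\ge1-o_\Lambda(1)$ along these fields. Consecutive fields have ratio tending to one and $\mathcal M$ is increasing, so the lower bound follows.

For the upper bound, interpolate on a torus through the couplings $J_t+v(J-J_t)$. The GHS inequality bounds the $v$-derivative of the magnetization $\mathsf m$ by $\mu\,\mathsf m\,\partial_h\mathsf m$. Let $\bar m$ be its value at $v=1$ and field $h$. Grönwall's inequality along the line $v\mapsto h+(1-v)\mu\bar m$ shows that $\mathsf m\ge\bar m$ on that line. In infinite volume, we obtain
$$\mathcal M(h)\le\mathcal M_t\big(h+\mu\mathcal M(h)\big).$$

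Suppose that $\mathcal M(h)\ge m_0:=(1+\varepsilon)m_h$ for arbitrarily small $h$. Since $\mathcal M_t$ is concave, $m_0\le\mathcal M_t(h+\mu m_0)$. Choose $t$ with $\mu=m_0^2(\log1/h)^{-1/2}$. Then $t\sim\frac4{3d}\log\frac1h$, so
$$\lambda m_h^3\sim6h,\qquad\lambda m_0^2\ll\mu\ll m_0^2.$$
Apply (B) with $V\le25$ and divide by $U$. This gives
$$m_0/U\le h+\mu m_0-(1+o(1))\lambda m_0^3/6.$$
By Proposition 6(iii), $m_0/U-\mu m_0=O(\lambda\mu m_0)=o(h)$. Hence $(1+\varepsilon)^3\le1+o(1)$, a contradiction. ∎

### 3.3. Proof of Proposition 4

By Lemma 7(i), $\log\mathbb Ee^{hNm}\le NhM(\beta_c,h)$. Let $u\in(0,1]$ and $h=cu^3/\log(2/u)$. By Theorem 3, $M(\beta_c,h)\le u/2$ if $c$ is small. Markov's inequality gives
$$\mathbb P(|m|\ge u)\le2\exp\big(-cNu^4/\log(2/u)\big).$$
If $u=x(N/\log N)^{-1/4}$ with $x\ge1$, then $\log(2/u)\le C\log N$, which gives the claim. For $x<1$, the claim is trivial once $c\le\log2$. ∎

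### 3.4. Proof of Lemma 5

We begin with a bound on the correlation length.

**Lemma 8.** *Suppose that $\mu U\le2$ and $\eta jU\le1/8$ on $[t_0,t]$. Then*
$$\sum_xG(x)e^{c|x|/r}\le CU.$$
*The constants do not depend on $t$, and are uniform for $\beta$ in a compact set on which $U(\beta,t_0)<\infty$.*

*Proof.* Let $U^\theta$ and $j^\theta$ be the sums of $G$ and $\dot J$ against $\cosh(\theta x_i)$. The loop term in (1) is negative and $\cosh\ge1$. So $\dot U^\theta\le j^\theta(U^\theta)^2-L_2$. For $\mathcal E=1/U-1/U^\theta$, this gives
$$\dot{\mathcal E}\le j^\theta-j+2\eta jU\,\mathcal E\le C\theta^2e^{(2-\alpha)s}+\tfrac14\mathcal E$$
at times $s\le t$, provided $\theta\le1/r$.

By (D), $\mathcal E(t_0)\le C\theta^2$ for small $\theta$. Since $2-\alpha\ge1/2$, we get $\mathcal E(s)\le C\theta^2e^{(2-\alpha)s}$. For $\theta=c/r$ with $c$ small, this is at most $\mu_s/4\le1/(2U)$. Thus $U^\theta$ cannot blow up, and $U^\theta\le2U$. ∎

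Let $B_R=\sum_{|x|_\infty\le R}g_c(x)^2$. Call a sequence $(\beta_i,K_i)$ *admissible* if $\beta_i\le\beta_c$, $\beta_i\to\beta_c$, the $K_i\le J$ have finite range and $U<\infty$, and $K_i\to J$ pointwise. Along such a sequence, Griffiths' inequality shows that $g:=G/\beta$ is at most $g_c$ and converges to it pointwise.

**Step 1: if $B_\infty=\infty$, then $\lambda\to0$ along admissible sequences.** This is a qualitative form of the clustering argument of [2]. By (D), we may replace $\mathbb Z^d$ by tori so large that $\lambda$ changes by $o(1)$ and $g$ still converges pointwise to $g_c$.

Let $\mathbf P^{E,F}$ be the law of the sum of two independent random currents with source sets $E$ and $F$. Let $\mathcal C(x)$ be the cluster of $x$ in this sum. A tilde refers to a second, independent sum. We use four facts valid for finite ferromagnets ([2], Section 3 and Appendix A):

(a) $|u_4(x,y,z,w)|\le2\beta^2g(x-y)g(z-w)\,\mathbf P^{xy,\emptyset}\otimes\mathbf P^{zw,\emptyset}\big(\mathcal C(x)\cap\tilde{\mathcal C}(z)\ne\emptyset\big)$;

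(b) $g(x-y)\,\mathbf P^{xy,\emptyset}(v\in\mathcal C(x),\,\cdot\,)=g(x-v)g(v-y)\,\mathbf P^{vx,vy}(\,\cdot\,)$;

(c) $\mathbf P^{0x,0y}(\mathcal C(0)\cap S=\emptyset)\le\mathbf P^{0x,\emptyset}(\mathcal C(0)\cap S=\emptyset)$ for every set $S$;

(d) $g(x)\,\mathbf P^{0x,\emptyset}(v,w\in\mathcal C(0))\le g(v-w)\{g(v)g(x-w)+g(w)g(x-v)\}$.

In (a), write the indicator of the event as $\sum_v\mathbf 1\{v\in\mathcal C\cap\tilde{\mathcal C}\}/|\mathcal C\cap\tilde{\mathcal C}|$. Apply (b) to both sums of currents, and sum over all positions. Next use $1/k=\int_0^1z^{k-1}dz$, and note that $\mathbb Ez^{|\mathcal C\cap S|}$ is the probability that $\mathcal C$ avoids a random subset of $S$. Applying (c) to each cluster in turn gives
$$\lambda\le2\beta^{-2}\,\mathbb E\,|\mathcal C\cap\tilde{\mathcal C}|^{-1}.\tag7$$
Here $\mathcal C$ and $\tilde{\mathcal C}$ are independent clusters of $0$ under $\mathbf P^{0x,\emptyset}$, each with its own $x$ chosen proportionally to $g(x)$. By (b) and (d),
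$$\mathbb P(v\in\mathcal C)=g(v),\qquad\mathbb P(v,w\in\mathcal C)\le(g(v)+g(w))\,g(v-w).$$

Let $\xi_R=|\mathcal C\cap\tilde{\mathcal C}\cap[-R,R]^d|/B_R$. Along the admissible sequence, $\mathbb E\xi_R\to1$ and
$$\limsup\mathbb E\xi_R\xi_{\tilde R}\le\frac1{B_RB_{\tilde R}}\sum_{|v|_\infty\le R}\ \sum_{|w|_\infty\le\tilde R}(g_c(v)+g_c(w))^2g_c(v-w)^2.\tag8$$

Since $B_R\le(2R+1)^d$, there are arbitrarily large $R$ with $B_{4R}\le5^dB_R$. Pigeonholing inside $[R,2R]$, we find an unbounded set of radii along which $B_{2R}\le CB_R$ and $B_{R+k}/B_R\to1$ for each fixed $k$.

For such radii, (8) is bounded when $\tilde R=R$. For fixed $R$, it tends to $1$ as $\tilde R\to\infty$, by (E) and $B_\infty=\infty$. Therefore the average of $\xi_R$ over many large, widely separated radii has arbitrarily small limiting variance. It follows that $|\mathcal C\cap\tilde{\mathcal C}|\to\infty$ in probability, and (7) gives $\lambda\to0$.

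**Step 2: the loop is small.** Take an admissible sequence and times $t_i\to\infty$ with $\mu_{t_i}U\le3$. We claim that $\eta\to0$, where $\eta$ is computed at $K_i$ in the direction $\dot J_{t_i}$.

If $B_\infty=\infty$, this follows from Step 1, (3) and (5). Otherwise $g_c\in\ell^2$, and (C) gives
$$\eta\le C\sup_{|z|\ge e^{t_i}/2}(g_c*g_c)(z)\to0.$$

**Step 3: $\mu U\to1$.** Fix $\varepsilon<1/2$. By Step 2, there are $t_0$ and $\beta_0<\beta_c$ such that $\eta\le\varepsilon/2$ whenever $t\ge t_0$, $\beta\in[\beta_0,\beta_c)$, $\mu_tU\le3$, and $K$ is a finite-range coupling with $J_{t_0}\le K\le J$.

Suppose that $\mu U\ge1+\varepsilon$ at some such $(\beta,t)$. We continue from $J_t$ with pauses. During a pause, $K$ is frozen while $t$ advances, so $\mu U$ decreases. First pause until $\mu U=1+\varepsilon$. Then let $\dot K=\dot J_t$. By (3),
$$(\mu U)'=\mu U(1-\eta)-1,$$
which is positive for $\mu U\in[1+\varepsilon,1+2\varepsilon]$. If $\mu U$ reaches $1+2\varepsilon$, pause until it returns to $1+\varepsilon$, and repeat.

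Each of these later pauses lasts at least $c\varepsilon$, so the construction continues for all time. It keeps $K\le J$ and $U\ge1/\mu_t\to\infty$. This contradicts $\chi(\beta)<\infty$.

Letting $\beta\uparrow\beta_c$, we conclude that $\mu U\le1+\varepsilon$ at $\beta_c$ for all $t\ge t_0$. Conversely, $\chi(\beta_c)=\infty$ and (3) give
$$\frac1U=\int_t^\infty j(1-\eta)\le\mu_t.\tag9$$

**Step 4: $B_\infty=\infty$.** By Steps 2 and 3, Lemma 8 applies at $\beta_c$. Hence $\sum_{|x|\le Cr}g_c(x)\ge cr^{d/2}$ for large $r$. If $g_c$ were square summable, this sum would be $o(r^{d/2})$. Thus $B_\infty=\infty$, and Step 1 finishes the proof. ∎

### 3.5. Proof of Proposition 6

**Step 1: $V\le20$ eventually at $\beta_c$.** By Lemma 5, $\varrho\lambda\to0$ and $jU\asymp1$. By (P), it suffices to rule out the case that $V>20$ at all large times. In that case, (2) gives
$$(\log\lambda^2V)'\le7\eta-1+10/V\le-1/3.$$
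So $\lambda$ decays exponentially in $t$.

On the other hand, Lemma 8 and (D) show that points of diameter greater than $C_1rt$ contribute at most $r^{-100}$ to $U_6$, if $C_1$ is large. Apply the bound $\kappa_6\le C|\kappa_4|^{3/2}$ to a box of side $4C_1rt$. Using (A), we get
$$U_6\le C(rt)^{d/2}U_4^{3/2}+r^{-100}.$$
Since $U_4\ge2\beta^2$ and $U\asymp r^{d/2}$, this implies
$$\lambda V\le Ct^{d/2}\lambda^{1/2}+Cr^{-94}\to0.$$
Then (3) gives $(\log\lambda)'\to0$, contradicting exponential decay.

**Step 2: the derivative in $\beta$.** The parameter $\beta$ does not appear in (1), so $\partial$ commutes with the flow. Put
$$\zeta=\partial\log U=ZU,\qquad\zeta_4=\partial\log U_4,\qquad Q=\zeta_4/\zeta.$$
By (A), $0\le\partial L_{2k}\le\frac12\|\dot J\|_\infty\partial U_{2k+2}$. Apply $\partial$ to (2). While $V\le30$, we obtain
$$(\log\zeta)'=1+\eta-\Pi,\qquad0\le\Pi\le\tfrac12\varrho\lambda Q,\qquad\zeta_4'\le4\zeta+15\varrho\lambda\zeta_4.\tag{10}$$
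Hence $Q'\le4-Q+\varrho\lambda Q(15+Q/2)$. When $\varrho\lambda\le1/100$, any bound $Q\le Q_0$ with $Q_0\in[6,7]$ therefore persists.

We claim that $Q\le6$ eventually at $\beta_c$. Fix a large time $s$. Consider the variation that increases $\beta$ while keeping $\beta J_s$ fixed, so that only the later edges are strengthened. It also satisfies (10), and it starts from $\zeta=1$, $\zeta_4=2$. So it has $Q\le6$ and $(\log\zeta)'\to1$. By (A), the full variation has a larger $\zeta$.

If the full variation had $Q>6$ at all large times, (10) would give $(\log\zeta_4)'\le2/3+o(1)$. This is incompatible with $\zeta_4>6\zeta$, and the claim follows.

**Step 3: nearby temperatures.** Applying (2) in the direction $J_t$ gives
$$0\le\partial U\le CU^2,\qquad0\le\partial U_4\le CUU_4.$$
Thus $Z\le C$. For small $\delta$ it also follows that, in $\mathcal R_0$,
$$U\text{ and }\lambda\text{ are within a factor }1+O(|\beta-\beta_c|e^{\alpha t})\text{ of their values at }\beta_c.\tag{11}$$

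Choose $t_0$ large and then $\delta$ small. By Lemma 5 and (11), throughout $\mathcal R$ we have $\mu U\le2$, $\varrho\lambda\le1/100$ and $\eta jU\le1/8$. In $\mathcal R_0$ we have $\mu U\ge1/2$.

By continuity, $V\le25$ and $Q\le7$ at time $t_0$, and these bounds persist. Since $(\log Z)'=2\eta-\Pi$, part (i) follows from (P) and (5).

For the rest of the proof we work in $\mathcal R_0$, where $jU\asymp1$ and $\lambda\to0$ uniformly. By (4), $W\le C$. Applying $\partial$ to the equation for $U_6$ shows that $f=\partial U_6/(\zeta\lambda^2U^7)$ satisfies $f'\le(-2+O(\lambda))f+C$. So $f\le C$.

By (1) and Lemma 8,
$$\dot G(x)\le(G*\dot J*G)(x)\le Cr^{-\alpha}e^{-c|x|/r}.$$
Integrating from $t_0$ gives the bound on $G$ in (ii).

**Step 4: dependence on the momenta.** Hats denote Fourier transforms. The momenta $k_i\in[-\pi,\pi]^d$ sum to zero modulo $2\pi$. Write $\int dk$ for the normalized integral, and put $p=\widehat{\dot J}$. Poisson summation gives, for large $t$,
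$$r^\alpha p(k)=\hat\psi(rk)+O(r^{-10}),\qquad\int|p|\,dk\le Cr^{-d-\alpha}.$$
Consequently $\omega(k):=p(k)\hat G(k)/(jU)$ satisfies $|\omega|\le1$, and $|\omega(k)|\le1-c$ when $r|k|\ge1$.

Let $Y$ run over the ten partitions of six momenta into two triples, and let $k_Y$ be the total momentum of one triple. Equation (1) and Step 3 give
$$\begin{aligned}\hat G'&=\omega\hat G+O(\lambda U),\\ \hat u_4'&=\textstyle\sum_i\omega(k_i)\,\hat u_4+O(\lambda^2U^4),\\ \hat u_6'&=\textstyle\sum_i\omega(k_i)\,\hat u_6+(jU)^{-1}\sum_Yp(k_Y)\,\hat u_4\hat u_4+O(\lambda^3U^7).\end{aligned}$$
In the last sum, each factor $\hat u_4$ is evaluated at one triple and the negative of its total momentum. Applying $\partial$ to the equations for $\frac d{dt}\hat G$ and $\frac d{dt}\hat u_4$ gives the linearized equations, with the error bounds multiplied by $\zeta$.

Define $e_1,\dots,e_4$ by
$$\begin{aligned}\hat u_4&=-\lambda\textstyle\prod_i\hat G(k_i)+e_1\lambda U^4,\\ \hat u_6&=\lambda^2\textstyle\prod_i\hat G(k_i)\sum_Y\hat G(k_Y)+e_2\lambda^2U^7,\\ \partial\hat G&=Z\hat G^2+e_3ZU^2,\\ \partial\hat u_4&=-\lambda Z\textstyle\prod_i\hat G(k_i)\sum_i\hat G(k_i)+e_4\lambda ZU^5.\end{aligned}\tag{12}$$
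They are bounded, by (A) and Step 3. Recall that $(\log U)'=1+O(\lambda)$, while $(\log\lambda)'$ and $(\log Z)'$ are $O(\lambda)$. Substitution yields
$$\begin{aligned}e_1'&=-\big(4-\textstyle\sum_{i\le4}\omega(k_i)\big)e_1+O(\lambda),\\ e_2'&=-\big(7-\textstyle\sum_{i\le6}\omega(k_i)\big)e_2+O(\lambda+\|e_1\|_\infty),\\ e_3'&=-(2-2\omega(k))e_3+O(\lambda),\\ e_4'&=-\big(5-\textstyle\sum_{i\le4}\omega(k_i)\big)e_4+O(\lambda+\|e_1\|_\infty+\|e_3\|_\infty).\end{aligned}$$

Let $|k|$ denote the largest of the momenta. Both $e_1$ and $e_3$ vanish at zero momentum. By Lemma 8, (C), and the bound $0\le\partial G\le G+G*J_t*G$,
$$|e_1|\le Cr|k|/\lambda,\qquad|e_3|\le Cr|k|/Z.\tag{13}$$

Fix a large $t$, and put $\Delta=C_2\log(1/\lambda)$ with $C_2$ large. Since $|\dot\lambda|\le C\lambda^2$, we have $\lambda\ge c/t$, and $\lambda$ is nearly constant on $[t-2\Delta,t]$. There are two cases.

- If $e^{t-\Delta}|k|\ge1$, the equation for $e_1$ is damped at a rate at least $c$ on $[t-\Delta,t]$. So $e_1(t)=O(\lambda)$.
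- Otherwise, (13) gives $e_1(t-2\Delta)=O(\lambda)$. The damping coefficient is nonnegative, so $e_1(t)=O(\lambda\Delta)$.

Thus $\|e_1\|_\infty=O(\lambda^{1/2})$. The equation for $e_2$ always has damping at least $1$, so $\|e_2\|_\infty=O(\lambda^{1/2})$ as well. The same argument bounds $e_3$ and $e_4$ by $O(\lambda^{1/2})$ once we know that $Z\ge\lambda^C$. We verify this in Step 6.

**Step 5: the equation for $\lambda$.** The loops are
$$L_2=-\tfrac12\int p(k)\,\hat u_4(0,0,k,-k)\,dk,\qquad L_4=\tfrac12\int p(k)\,\hat u_6(0,0,0,0,k,-k)\,dk.$$
Four partitions keep $k$ and $-k$ together, and six separate them. By (12), the main terms are therefore
$$\tfrac12\lambda U^2\int p\hat G^2\qquad\text{and}\qquad\tfrac12\lambda^2U^4\int p\hat G^2(4U+6\hat G).$$
Since $\dot\lambda=4\lambda L_2/U-L_4/U^4$ and $U^3\int|p|\le C$, we obtain
$$\dot\lambda=-3I\lambda^2+O(\lambda^{5/2}),\qquad I=\int p\,\hat G^3\,dk.\tag{14}$$

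We now compute $\lim I$ at $\beta_c$. Fix $q\ne0$, and put $k=q/r$ and $\Omega_s=\hat J(0)-\hat J_s(k)$. Let $\Lambda$ be large and fixed. At $s=t-\Lambda$, Lemmas 5 and 8 show that both $1/\hat G(k)$ and $\Omega_s$ equal $\mu_s(1+O(e^{-2\Lambda})+o(1))$.

On $[t-\Lambda,t]$, their difference has derivative $O(\lambda jU^2/\hat G^2)$. This is $o(\mu_t)$ as long as the two quantities remain comparable, and so they do remain comparable. At time $t$, the difference is therefore $\mu_t(O(e^{-(2-\alpha)\Lambda})+o(1))$. Letting $\Lambda\to\infty$ gives
$$r^{-\alpha}\hat G(q/r)\to\frac1{\Omega(q)},\qquad\Omega(q)=\int_{\mathbb R^d}\frac{1-\phi(|x|)\cos(q\cdot x)}{|x|^{3d/2}}\,dx.$$

By scaling, $\hat\psi=\alpha\Omega-q\cdot\nabla\Omega$. Since $2\alpha=d$, it follows that $2\hat\psi/\Omega^3=\operatorname{div}(q/\Omega^2)$. Also, $\Omega(q)\sim a|q|^{d/2}$ at infinity. Dominated convergence and the divergence theorem give
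$$I\to\frac1{(2\pi)^d}\int_{\mathbb R^d}\frac{\hat\psi}{\Omega^3}=\frac{|S^{d-1}|}{2(2\pi)^da^2}=\frac b3.$$

Thus $\lambda\sim1/(bt)$ at $\beta_c$. To extend this to $\mathcal R_0$, apply (11) at time $t-\log t$ and then use $|\dot\lambda|\le C\lambda^2$. Part (iii) follows from (9).

**Step 6: the equation for $Z$.** Part (i) now gives $Z\ge ct^{-C}$, so the bounds on $e_3$ and $e_4$ hold. By (12), the main term of $\partial L_2$ is $\lambda ZU^2\int p\hat G^2(U+\hat G)$. Since $\dot Z=2ZL_2/U-\partial L_2/U^2$,
$$\dot Z=-I\lambda Z+O(\lambda^{3/2}Z).$$
Together with (14), this gives
$$\frac d{dt}\log(Z^3/\lambda)=O(t^{-3/2}).$$
So $Z^3/\lambda$ tends to a limit $A^3\in(0,\infty)$ at $\beta_c$. The error is uniformly integrable, and $Z^3/\lambda$ is continuous in $\beta$ at each fixed time. Hence the convergence is uniform in $\mathcal R_0$. ∎

### 3.6. Proof of Lemma 7

Starting from $\mathbb T_n$, double the periods one at a time, in cyclic order. Consider one step, from $\mathbb B=\mathbb Z^d/\Gamma$ to $\tilde{\mathbb B}=\mathbb Z^d/\tilde\Gamma$.

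Regard $\mathbb B$ as a multigraph, with one edge for each $\Gamma$-orbit of pairs in $\mathbb Z^d$. A configuration on $\tilde{\mathbb B}$ is a pair $(\sigma,\tilde\sigma)$ of configurations on $\mathbb B$. Put $\tau=(\sigma+\tilde\sigma)/2$ and $\nu=(\sigma-\tilde\sigma)/2$. The two lifts of an edge $xy$ are either parallel or crossed. They contribute $2(\tau_x\tau_y+\nu_x\nu_y)$ or $2(\tau_x\tau_y-\nu_x\nu_y)$, respectively. Two independent copies of $\mathbb B$ correspond to making every edge parallel.

Let $S=\{x:\sigma_x\ne\tilde\sigma_x\}$. Given $S$, the variables $\tau$ on $S^c$ and $\nu$ on $S$ are independent Ising models at inverse temperature $2\beta$. Only $\tau$ feels the field.

Sum over $\nu$ using the random-cluster expansion. The weight of $(S,\tau)$ on $\tilde{\mathbb B}$ is then its weight for two independent copies, multiplied by $\Phi(S)$. Here $\Phi(S)$ is the probability that the random-cluster model on $S$ has no open cycle with an odd number of crossed edges. The function $\Phi$ takes values in $[0,1]$ and is decreasing in $S$.

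For two independent copies, the weight of $S$ is a product of Ising partition functions on $S$ and $S^c$. Both are log-supermodular in $S$, by Griffiths' inequalities. So the law of $S$ satisfies the FKG inequality. The conditional means of $\tau_x$ and $\tau_x\tau_y$ are decreasing in $S$. Therefore weighting by $\Phi$ increases their expectations.

It follows that the magnetization increases at each step. Passing to the limit proves (i).

At zero field, the inequality for $\tau_x\tau_y$ reads
$$G_{\mathbb B}(z)\le G_{\tilde{\mathbb B}}(z)+G_{\tilde{\mathbb B}}(z+w),\qquad w\in\Gamma\setminus\tilde\Gamma.\tag{15}$$
For the couplings in (ii), iteration and (D) give $G_{\mathbb B}(z)\le\sum_{w\in\Gamma}G(z+w)$, and likewise for $\tilde{\mathbb B}$.

Let $n_1\ge n$ be the shortest period of $\mathbb B$, and write $\mathcal Z$ for partition functions. By (15) and Proposition 6(ii), at times $s\in[t_0,t]$,
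$$\frac d{ds}\log\frac{\mathcal Z_{\mathbb B}^2}{\mathcal Z_{\tilde{\mathbb B}}}=|\mathbb B|\sum_z\dot J_s(z)\big(G_{\mathbb B}(z)-G_{\tilde{\mathbb B}}(z)\big)\le C(n_1e^{-s})^d\exp(-cn_1e^{-s}).$$
The same bound holds for $s\le t_0$, by comparison with $t_0$. Since $J_0=0$, integration gives
$$\mathbb E\Phi=\mathcal Z_{\tilde{\mathbb B}}/\mathcal Z_{\mathbb B}^2\ge1-Ce^{-cn_1/r}.$$

Hence the total spin on $\tilde{\mathbb B}$ is within $Ce^{-cn_1/r}$, in total variation, of the sum of two independent total spins on $\mathbb B$. Both have variance at most $2|\mathbb B|U$. By (B) and the Cauchy–Schwarz inequality, for $k\le3$,
$$|U_{2k}^{\tilde{\mathbb B}}-U_{2k}^{\mathbb B}|\le Ce^{-cn_1/r}|\mathbb B|^{k-1}U^k.$$
Finally, $|\mathbb B|\le C(n_1/r)^dU^2$. Summing over the steps and using (D) proves (ii). ∎

## References

[1] Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* **86**.

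[2] Aizenman, M. and Duminil-Copin, H. (2021). Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. *Ann. of Math.* **194**.

[3] Aizenman, M. and Fernández, R. (1988). Critical exponents for long-range interactions. *Lett. Math. Phys.* **16**.

[4] Bauerschmidt, R., Brydges, D. and Slade, G. (2014). Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model. *J. Stat. Phys.* **157**.

[5] Brézin, E. and Zinn-Justin, J. (1985). Finite size effects in phase transitions. *Nuclear Phys. B* **257**.

[6] Camia, F., Jiang, J. and Newman, C. M. (2022). Ising model with Curie–Weiss perturbation. *J. Stat. Phys.* **188**.

[7] Camia, F., Jiang, J. and Newman, C. M. (2023). Monotonicity of Ursell functions in the Ising model. *Comm. Math. Phys.* **401**.

[8] Chatterjee, S. and Dey, P. S. (2010). Applications of Stein's method for concentration inequalities. *Ann. Probab.* **38**.

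[9] Fisher, M. E., Ma, S. and Nickel, B. G. (1972). Critical exponents for long-range interactions. *Phys. Rev. Lett.* **29**.

[10] Fröhlich, J., Israel, R., Lieb, E. H. and Simon, B. (1978). Phase transitions and reflection positivity. I. *Comm. Math. Phys.* **62**.

[11] Hara, T., Hattori, T. and Watanabe, H. (2001). Triviality of hierarchical Ising model in four dimensions. *Comm. Math. Phys.* **220**.

[12] Hara, T. and Tasaki, H. (1987). A rigorous control of logarithmic corrections in four-dimensional $\varphi^4$ spin systems. II. *J. Stat. Phys.* **47**.

[13] Hutchcroft, T. (2025). Critical long-range percolation I: High effective dimension; III: The upper critical dimension. Preprints.

[14] Lebowitz, J. L. (1972). Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems. *Comm. Math. Phys.* **28**.

[15] Liu, Y., Panis, R. and Slade, G. The torus plateau for the high-dimensional Ising model. arXiv:2405.17353.

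[16] Luijten, E. and Blöte, H. W. J. (1997). Classical critical behavior of spin models with long-range interactions. *Phys. Rev. B* **56**.

[17] Michta, E., Park, J. and Slade, G. Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.

[18] Newman, C. M. (1975). Inequalities for Ising models and field theories which obey the Lee–Yang theorem. *Comm. Math. Phys.* **41**.

[19] Panis, R. (2023). Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four. Preprint.

[20] Park, J. Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.

[21] Polchinski, J. (1984). Renormalization and effective Lagrangians. *Nuclear Phys. B* **231**.

[22] Prodromidis, K.-I. and Sly, A. Distribution of the magnetization of the critical Ising model on sparse random graphs. arXiv:2603.28702.

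[23] Shlosman, S. B. (1986). Signs of the Ising model Ursell functions. *Comm. Math. Phys.* **102**.

[24] Simon, B. (1980). Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* **77**.

[25] Watanabe, Y. A covering conjecture for the first Lee–Yang zero of the ferromagnetic Ising model. arXiv:2612.02542.
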